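\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\bdy}{\partial}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\QC}{\operatorname{QC}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\tr}{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\setminus}{\smallsetminus}

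\title{Cusp shape and tunnel number for knots in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the cusp shapes of hyperbolic knots in $S^3$ are dense in the moduli space of the torus, and that they remain dense when the tunnel number is any fixed $n\geq 2$. In the meridian--longitude marking, every $\tau$ with $\Im\tau\geq 4/5$ is a limit of cusp parameters of such knots. For tunnel number one knots in $S^3$ we prove density outside an explicit neighborhood of the hexagonal torus, which has less than $5\%$ of the area of moduli space. Cusp shapes of knots of bounded tunnel number are also dense in every closed oriented 3-manifold.
\end{abstract}

\maketitle

\section{Introduction}\label{Sec:Intro}

We compare two invariants of a hyperbolic knot $K\subset S^3$.

One comes from geometry. Normalize the holonomy of $S^3\setminus K$ so that the meridian acts by $z\mapsto z+1$. The longitude, suitably oriented, then acts by $z\mapsto z+\tau(K)$ with $\Im\tau(K)>0$. The \emph{cusp parameter} $\tau(K)$ is a point of the Teichm\"uller space $\HH^2$ of the torus. Its image in the moduli space $\HH^2/\PSL(2,\ZZ)$ is the \emph{cusp shape}.

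The other comes from topology. The \emph{tunnel number} of $K$, or of any 3-manifold with one torus boundary component, is one less than the minimal genus of a Heegaard splitting of its exterior, or of the manifold.

Nimershiem~\cite{Nimershiem} proved that cusp shapes of finite volume hyperbolic 3-manifolds are dense. Dang and Purcell~\cite{DangPurcell} proved that they are still dense among one-cusped manifolds of any fixed tunnel number. Their construction does not control the Dehn fillings of the manifolds it produces. A knot complement is far more constrained, since one of its fillings is $S^3$. We show that this constraint does not prevent density.

\begin{theorem}\label{Thm:TunnelN}
Let $n\geq 2$. For every $\tau\in\CC$ with $\Im\tau\geq 4/5$ and every $\epsilon>0$, there is a hyperbolic knot $K\subset S^3$ of tunnel number $n$ with $|\tau(K)-\tau|<\epsilon$.
\end{theorem}

Every point of moduli space has a representative with $\Im\tau\geq\sqrt3/2>4/5$, so we obtain the following.

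\begin{corollary}\label{Cor:Dense}
For each $n\geq 2$, the cusp shapes of hyperbolic tunnel number $n$ knots in $S^3$ are dense in the moduli space of the torus.
\end{corollary}

If arbitrary markings are allowed, as in~\cite{DangPurcell}, this is the same as density in Teichm\"uller space. In the meridian--longitude marking, some positive lower bound on $\Im\tau$ is necessary; see Proposition~\ref{Prop:Lower}. For tunnel number one we reach a slightly smaller region.

\begin{theorem}\label{Thm:Tunnel1}
Suppose that $\Im\tau>1/2$ and $|2\tau-i-m|\geq 1$ for all $m\in\ZZ$; this holds whenever $\Im\tau\geq1$. Then for every $\epsilon>0$ there is a hyperbolic knot $K\subset S^3$ of tunnel number one with $|\tau(K)-\tau|<\epsilon$.
\end{theorem}

The ambient manifold can also be prescribed.

\begin{theorem}\label{Thm:AnyY}
Let $Y$ be a closed, connected, oriented 3-manifold of Heegaard genus $g$. The cusp shapes of hyperbolic knots in $Y$ of tunnel number at most $\max\{2,g\}$ are dense in the moduli space of the torus.
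\end{theorem}

We are not aware of an earlier proof that cusp shapes of knots in $S^3$ are dense, even with no restriction on tunnel number. Purcell~\cite{Purcell} estimated the cusp shapes of highly twisted knots. Using work of Baker~\cite{Baker}, Dang and Purcell showed that a sequence of Berge knots has cusp shapes converging to the $1\times2$ rectangle. Purcell and Souto~\cite{PurcellSouto} showed that many hyperbolic manifolds are geometric limits of knot complements; see also~\cite{FPS}. Their theorem does not prescribe the shape of the cusp of the approximating knots. For recent work on the structure of tunnel number one groups, see Elzenaar~\cite{Elzenaar}.

Theorem~\ref{Thm:Tunnel1} falls short of density. The region $\Im\tau\geq1$ accounts for a fraction $3/\pi>0.95$ of the hyperbolic area of moduli space. The shapes that the theorem misses are those in the standard fundamental domain with $|\tau-(\pm1+i)/2|<1/2$, and they form a neighborhood of the hexagonal torus. We have not been able to settle the following.

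\begin{question}
Are the cusp shapes of tunnel number one knots in $S^3$ dense near the hexagonal torus?
\end{question}

As in~\cite{DangPurcell}, and before that in~\cite{CLP,BurtonPurcell}, we glue maximally pinched manifolds along 3-punctured spheres and then Dehn fill. Filling twists the Heegaard splitting along the pinched curves, which in general changes the ambient manifold. Two further ingredients deal with this. First, we construct pinched compression bodies with a given cusp parameter in which one pinched curve bounds a disk once the meridian is filled (Sections~\ref{Sec:Structures} and~\ref{Sec:Spaces}). Second, we show that one such curve is enough: the twists along all the other pinched curves can be combined into twists along disks (Section~\ref{Sec:Knots}). Band sums of disks and conjugation by large twists are used in a related way by Minsky, Moriah and Schleimer~\cite{MMS}. Section~\ref{Sec:Handlebodies} provides the handlebody, and controls the longitude and the tunnel number.

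\section{Hyperbolic structures from right-angled polyhedra}\label{Sec:Structures}

Fix $n\geq1$, and let $\FF_n$ denote the free group of rank $n$. Put
\[
\calR_1=\{\tau : \Im\tau>\tfrac12,\ |2\tau-i-m|>1 \text{ for all } m\in\ZZ\},
\qquad
\calR_n=\{\tau:\Im\tau>\tfrac45\}\quad(n\geq2).
\]
The closures of these sets contain the regions in Theorems~\ref{Thm:Tunnel1} and~\ref{Thm:TunnelN}. For each $\tau\in\calR_n$ we build a Kleinian group with a cusp of parameter $\tau$. The group has some auxiliary cusps, to be filled later.

The methods of construction are standard. We use checkerboard colored right-angled polyhedra, as for fully augmented links~\cite[Appendix]{LackenbyVolume}. We then enlarge a rank one cusp to a rank two cusp by adding a translation, as in~\cite{Bromberg}. For $n=1$ the polyhedron describes two intersecting 3-punctured spheres, a configuration studied by Yoshida~\cite{Yoshida}.

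\subsection{The polyhedra}
In the upper half space model, take the vertical planes
\[ A_0=\{\Re z=0\},\qquad A_1=\{\Re z=1\},\qquad B=\{\Im z=0\},\]
and the hemispheres in the table below. Throughout this section $j\in\{0,1\}$.
\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|c|c|c}
 & \text{hemisphere} & \text{center} & \text{radius}\\ \hline
\text{all } n & A & \frac12 & \frac12\\ \hline
n=1 & E_j & j+\frac12 i & \frac12\\ \hline
n\geq2 & E_j & j+\frac25 i & \frac25\\
 & F & \frac12+\frac{41}{80}i & \frac{9}{80}\\
 & G_0,\ G_1 & \frac{23}{64}+\frac58 i,\ \ \frac{41}{64}+\frac58 i & \frac{9}{64}
\end{array}
\]
Let $\Pi$ be the part of $\{0\leq\Re z\leq1,\ \Im z\geq0\}$ lying outside the hemispheres. When $n=1$, ignore everything below that involves $F$ or $G_j$.

The orthogonal pairs of faces are
\[
(A_j,B),\quad (A,B),\quad (E_j,A),\quad (E_j,A_j),\quad (F,A),\quad (G_j,F),\quad (G_j,E_j).
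\]
All other pairs bound half spaces that are disjoint or tangent at infinity. The only identities needed to check this are $9^2+40^2=41^2$ and $(\frac{23}{64})^2+(\frac{9}{40})^2=(\frac25)^2+(\frac9{64})^2$. Thus $\Pi$ is right-angled and has no finite vertices.

The faces $A_j,B,A,E_j$ meet at an ideal vertex at $j$. For $n\geq2$, the faces $E_j,A,F,G_j$ meet at an ideal vertex $v_j$, where $v_0=(16+20i)/41$ and $v_1=(25+20i)/41$. The rest of $\Pi$ at infinity is a single polygon. Its sides lie on $A_0,E_0,E_1,A_1$ when $n=1$, and on $A_0,E_0,G_0,G_1,E_1,A_1$ when $n\geq2$. Two of its corners are cusps. One is $\infty$. The other is the point $y$ where $E_0$ touches $E_1$ (for $n=1$) or $G_0$ touches $G_1$ (for $n\geq2$).

Use the same letter for a face and for the reflection in it. Let $R$ be the reflection group of $\Pi$, and $R^+$ its orientation preserving subgroup. Consider the half turns
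\[
a_j=A_jB,\qquad a=AB,\qquad e_j=E_jA,\qquad f=FA,\qquad g_j=G_jF.
\]
These correspond to a spanning tree in the graph of orthogonal pairs. The half turns in the remaining edges are $E_jA_j=e_jaa_j$ and $E_jG_j=e_jfg_j$. So the Coxeter presentation of $R$ gives
\begin{equation}\label{Eqn:Pres}
R^+=\langle\, a_j,a,e_j,f,g_j \mid a_j^2,\ a^2,\ e_j^2,\ f^2,\ g_j^2,\ (e_jaa_j)^2,\ (e_jfg_j)^2\,\rangle .
\end{equation}

Color $A_j,A,G_j$ white and $B,E_j,F$ black. Orthogonal faces have different colors, so the kernel $H$ of the resulting map $R\to(\ZZ/2)^2$ is torsion free. It is the subgroup of $R^+$ consisting of words of even length in the generators of~\eqref{Eqn:Pres}. Up to conjugacy, the maximal parabolic subgroups of $H$ are:
\begin{itemize}
\item the rank two groups $\langle a_ja,\,e_ja\rangle$ fixing $j$ and $\langle e_jf,\,g_jf\rangle$ fixing $v_j$, which we call \emph{auxiliary};
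\item the cyclic group generated by $\alpha=a_1a_0\colon z\mapsto z+2$;
\item the cyclic group fixing $y$, generated by $s=e_0e_1$ if $n=1$, and by $s=g_0g_1$ if $n\geq2$.
\end{itemize}

\begin{lemma}\label{Lem:Group}
Let $\tau\in\calR_n$ and let $\beta\colon z\mapsto z+2\tau$. There is a torsion free, geometrically finite Kleinian group
\[
\Gamma=\bigl(H*_{\langle\alpha\rangle}\langle\alpha,\beta\rangle\bigr)*\FF_{\max\{n-2,0\}}
\]
whose conformal boundary is a connected surface of genus $n$ with two punctures. Up to conjugacy, its maximal parabolic subgroups are $\langle\alpha,\beta\rangle$, $\langle s\rangle$, and the auxiliary groups.
\end{lemma}

\begin{proof}
Let $U$ be the union of the closed half balls bounded by the hemispheres and by their images under $\langle A_0,A_1,B\rangle$. Then $\HH^3/H$ is obtained from $(\HH^3\setminus\operatorname{int}U)/\langle\alpha\rangle$, which consists of four copies of $\Pi$, by pairing spherical faces.

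The translates $\beta^kU$, $k\in\ZZ$, are pairwise disjoint. For $n\geq2$ this is because $U$ lies in $\{|\Im z|\leq 4/5\}$. For $n=1$, the half balls have radius $1/2$ and centers in $\ZZ\pm i/2$ and $\ZZ+1/2$. The inequalities $|2\tau-i-m|>1$ separate those centered on $\ZZ+i/2$ from those centered on $\ZZ-i/2+2\tau$. They also force $\Im 2\tau>1+\sqrt3/2$, which separates all other pairs.

Hence the same face pairings apply to $(\HH^3\setminus\bigcup_k\beta^k\operatorname{int}U)/\langle\alpha,\beta\rangle$. The edge cycles are unchanged, as are the cycles at ideal vertices other than $\infty$. By the Poincar\'e polyhedron theorem~\cite{Maskit}, the group $\langle H,\beta\rangle$ is discrete and geometrically finite, is the stated amalgam, and has the stated parabolic subgroups.

At infinity we are left with the region between $U$ and $\beta U$, modulo $\alpha$. This is connected, so the conformal boundary is connected. It has two punctures, both from $s$. Its Euler characteristic is that of the four copies of the polygon glued together, namely $-2$ for $n=1$ and $-4$ for $n\geq2$. This finishes the cases $n=1,2$.

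For $n>2$, add $n-2$ loxodromic generators pairing small disjoint round disks in the interior of this region. By Klein combination, each adds a free factor $\ZZ$ to the group and a handle to the conformal boundary.
\end{proof}

\subsection{Filling the auxiliary cusps}
For $k\geq1$, let $\Gamma_k$ be the quotient of $\Gamma$ by the relations
\begin{equation}\label{Eqn:Slopes}
e_ja=(a_ja)^k,\qquad g_jf=(e_jf)^k .
\end{equation}
These kill one slope on each auxiliary cusp, and the slopes go to infinity with $k$.

\begin{lemma}\label{Lem:Filled}
We have $\Gamma_k=\langle\alpha,\beta\rangle*\FF_n$ with $\langle\alpha,\beta\rangle\cong\ZZ^2$. The image of $s$ in $\Gamma_k$ lies in the normal closure of $\alpha$, and is nonzero in $H_1(\Gamma_k)$.
\end{lemma}

\begin{proof}
Each slope in~\eqref{Eqn:Slopes} is inverted under conjugation by $a$ or by $f$, and these lie in $R^+\setminus H$. So the slopes have the same normal closure in $H$ as in $R^+$.

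In the quotient of $R^+$ we may eliminate
\begin{equation}\label{Eqn:Elim}
e_j=(a_ja)^ka,\qquad g_j=(e_jf)^kf .
\end{equation}
The relations of~\eqref{Eqn:Pres} involving $e_j$ or $g_j$ become redundant, because a word of odd length in two involutions has square $1$. The quotient of $R^+$ is therefore the free product of the order two groups generated by $a_0$, $a_1$, $a$ and (for $n\geq2$) $f$. The quotient $H_k$ of $H$ is its even subgroup, which is free on $\alpha=a_1a_0$, $aa_0$ and (for $n\geq2$) $fa_0$. With Lemma~\ref{Lem:Group}, this gives the first statement.

Since $a_0$ inverts $\alpha$, the normal closure of $\alpha$ in $H_k$ is normal in the whole free product. Killing it makes $a_0=a_1$. By~\eqref{Eqn:Elim} this gives $e_0=e_1$, and then $g_0=g_1$. So it kills $s$.

Finally, let $a_0,a,f$ act on $\ZZ$ by $x\mapsto-x$, and let $a_1$ act by $x\mapsto1-x$. Then $e_0,g_0$ act by $x\mapsto -x$, while $e_1$ acts by $x\mapsto k-x$ and $g_1$ by $x\mapsto k^2-x$. The group $H_k$ acts by translations, so we get a homomorphism $H_k\to\ZZ$ taking $s$ to $-k$ or $-k^2$. It extends to $\Gamma_k$ by sending the other generators to $0$.
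\end{proof}

\section{Deforming to maximally pinched structures}\label{Sec:Spaces}

For a geometrically finite group $\Gamma$, let $\QC(\Gamma)$ be its quasiconformal deformation space. We view it inside the space of conjugacy classes of discrete faithful representations, with the algebraic topology. Following~\cite{DangPurcell}, we call a geometrically finite manifold \emph{maximally pinched} if its conformal boundary consists of 3-punctured spheres. Such manifolds are also known as maximal cusps. We use the following theorem of Canary, Culler, Hersonsky and Shalen.

\begin{theorem}[\cite{CCHS}]\label{Thm:CCHS}
If $\Gamma$ is torsion free and geometrically finite with connected conformal boundary, then maximally pinched representations are dense in the boundary of $\QC(\Gamma)$.
\end{theorem}

Now let $\Gamma$ be the group of Lemma~\ref{Lem:Group}. Suppose that a representation $\rho$ takes $\alpha,\beta$ to parabolics. Define $\tau(\rho)$ by conjugating so that they act as $z\mapsto z+1$ and $z\mapsto z+\tau(\rho)$. This is a continuous function of $\rho$. The group $\Gamma$ is not itself a boundary point of $\QC(\Gamma)$, so we first move to the boundary without changing the cusp parameter.

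\begin{lemma}\label{Lem:Boundary}
There is a point $\rho_1$ in the boundary of $\QC(\Gamma)$ with $\tau(\rho_1)=\tau$.
\end{lemma}

\begin{proof}
Let $X$ be the set of homomorphisms $\rho\colon\Gamma\to\PSL(2,\CC)$ such that $\rho(\alpha)=\alpha$, $\rho(\beta)=\beta$, and $\tr^2\rho(\gamma)=4$ for every parabolic $\gamma\in\Gamma$. This is an affine algebraic set.

Near the inclusion, $\QC(\Gamma)$ is holomorphically parametrized by the Teichm\"uller space of the conformal boundary~\cite{Bers,MaskitSelf}, which has complex dimension $3n-1\geq2$. Normalize the quasiconformal maps to fix $0,2,\infty$. Then $\rho(\alpha)=\alpha$, and $\tau(\rho)$ is holomorphic. The level set $\tau(\rho)=\tau$ has positive dimension at the inclusion. So some irreducible component $X_0$ of $X$ contains both the inclusion and a representation not conjugate to it.

Let $X_1\subset X_0$ be the set of quasiconformal deformations. It is nonempty, and it is open by Marden's stability theorem~\cite{Marden}. Suppose $X_1=X_0$. Then for each $\gamma\in\Gamma$, the regular function $\tr^2\rho(\gamma)$ on $X_0$ omits the interval $(0,4)$. A nonconstant regular function on an irreducible variety omits only finitely many values, so all these functions are constant. Hence all representations in $X_0$ are conjugate, a contradiction.

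Since $X_0$ is connected in the classical topology, it contains a point $\rho_1$ in the closure of $X_1$ but not in $X_1$. This is the required boundary point.
\end{proof}

\begin{definition}\label{Def:Pinched}
Let $C$ be the compression body obtained by attaching $n$ one-handles to one side of $T^2\times[0,1]$. Write $\bdy_-C$ for its torus boundary and $\Sigma$ for its boundary of genus $n+1$. Given a basis $\alpha,\beta$ of $\pi_1(\bdy_-C)$, let $V$ be the handlebody obtained by Dehn filling $C$ along $\alpha$.

A \emph{maximally pinched structure} on $C$ consists of a pants decomposition $P$ of $\Sigma$ and a complete finite volume hyperbolic metric on $C\setminus(\bdy_-C\cup P)$ with totally geodesic boundary. The curves of $P$ are the \emph{pinched curves}. The \emph{cusp parameter} of the structure is defined using $\alpha,\beta$ as above.
\end{definition}

\begin{proposition}\label{Prop:Pinched}
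For every $\tau\in\calR_n$ and $\epsilon>0$, there is a maximally pinched structure on $C$ such that
\begin{enumerate}
\item its cusp parameter is within $\epsilon$ of $\tau$, and
\item one of its pinched curves, $s$, bounds a disk in $V$ and is nonzero in $H_1(C)$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{Lem:Boundary} and Theorem~\ref{Thm:CCHS}, there is a maximally pinched representation $\rho$ in the closure of $\QC(\Gamma)$ with $|\tau(\rho)-\tau|<\epsilon/2$. Let $N$ be the convex core of $\HH^3/\rho(\Gamma)$. It has finite volume, and its boundary consists of totally geodesic 3-punctured spheres. Its rank two cusps correspond to $\langle\alpha,\beta\rangle$ and the auxiliary groups. The element $\rho(s)$ is parabolic, and $\langle s\rangle$ is a maximal abelian subgroup of $\Gamma$. So $s$ is represented by the core curve of a rank one cusp of $N$.

Double $N$ along its boundary. Fill the auxiliary cusps along the slopes~\eqref{Eqn:Slopes} in one half, and along their mirror images in the other. By Thurston's Dehn filling theorem~\cite{Thurston}, for large $k$ the result is hyperbolic, and its holonomy converges to that of the double as $k\to\infty$.

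The boundary curves of the 3-punctured spheres remain parabolic, so these spheres remain incompressible. They may therefore be isotoped to be totally geodesic~\cite{Adams}. Cutting along them gives a hyperbolic structure with geodesic boundary on the filling of $N$. For large $k$ its cusp parameter is within $\epsilon$ of $\tau$.

Let $N_k$ be the compact manifold underlying this filling. It is orientable and irreducible, and $\pi_1(N_k)=\Gamma_k=\langle\alpha,\beta\rangle*\FF_n$ by Lemma~\ref{Lem:Filled}. Cut $N_k$ along disks until its boundary is incompressible. The pieces have freely indecomposable fundamental groups, so they are balls and one copy of $T^2\times[0,1]$; see~\cite{Hempel}. The boundary torus carrying $\alpha,\beta$ is incompressible and so is not cut. Hence $N_k\cong C$.

By Lemma~\ref{Lem:Filled}, the curve $s$ is nonzero in $H_1(C)$ and null-homotopic in $V$. By Dehn's lemma it bounds a disk in $V$.
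\end{proof}

\section{Complementary handlebodies}\label{Sec:Handlebodies}

Keep the notation of Definition~\ref{Def:Pinched}. Let $d$ denote distance in the curve complex of $\Sigma$, and let $T_c$ be the Dehn twist along a curve $c$. For a handlebody $W$ with boundary $\Sigma$, let $D(W)$ be the set of essential curves bounding disks in $W$. For $\varphi\in\Mod(\Sigma)$, let $\varphi W$ be the handlebody with disk set $\varphi(D(W))$.

If $\varphi$ extends over $V$, then $V\cup\varphi W\cong V\cup W$. This applies in particular to $\varphi=T_c$ for $c\in D(V)$. The group $\Mod(V)$ of mapping classes that extend over $V$ acts transitively on the nonseparating curves of $D(V)$.

Call $W$ \emph{complementary} if $V\cup W\cong S^3$. In that case $C\cup W$ is a knot exterior with meridian $\alpha$. Its longitude is $\beta+\nu(W)\alpha$ for some integer $\nu(W)$.

The kernel of $H_1(C)\to H_1(V)$ is generated by $\alpha$. So each $c\in D(V)$ has class $\ell_c\alpha$ in $H_1(C)$, for an integer $\ell_c$ defined up to sign. If $c$ is separating then $\ell_c=0$.

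\begin{lemma}\label{Lem:Framing}
If $W$ is complementary and $c\in D(V)$, then $\nu(T_c^kW)=\nu(W)\pm k\ell_c^2$. The sign does not depend on $c$, $k$ or $W$.
\end{lemma}

\begin{proof}
Choose $x\in H_1(\Sigma)$ that vanishes in $H_1(W)$ and maps to $\beta$ in $H_1(V)$. Its image in $H_1(C)$ is the longitude $\beta+\nu(W)\alpha$. The class $T_c^kx=x+k\langle c,x\rangle c$ plays the same role for $T_c^kW$. Up to fixed sign conventions, both $\langle c,x\rangle$ and $\ell_c$ equal the algebraic intersection number of the disk bounded by $c$ with the core of the filling solid torus.
\end{proof}

Minsky, Moriah and Schleimer~\cite[Theorem~3.1]{MMS} proved that for each $g\geq2$ there are knots in $S^3$ whose exteriors have genus $g$ Heegaard splittings of arbitrarily large distance. The genus $g$ splitting of $S^3$ is unique~\cite{Waldhausen}, and every curve of $D(V)$ is within distance one of a nonseparating curve of $D(V)$. So their theorem implies the following.

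\begin{theorem}\label{Thm:MMS}
If $W$ is complementary, then $D(V)$ contains nonseparating curves arbitrarily far from $D(W)$.\qed
\end{theorem}

\begin{lemma}\label{Lem:Handlebody}
There is an integer $m\geq1$ with the following property. For every essential curve $q_0\subset\Sigma$ there is a complementary handlebody $W$ such that
\begin{enumerate}
\item $d(q_0,D(W))\geq4$;
\item $\nu(W)\equiv0\pmod m$;
\item if $\varphi$ is a product of $m$-th powers of Dehn twists and their inverses, then $\pi_1(C\cup\varphi W)$ cannot be generated by $n$ elements.
\end{enumerate}
\end{lemma}

\begin{proof}
The connected sum of $n$ trefoils has bridge number $n+1$, so its exterior has a Heegaard splitting of genus $n+1$. Every automorphism of $\bdy_-C$ extends over $C$. We may therefore write this exterior as $C\cup W_0$, with meridian $\alpha$ and longitude $\beta$.

Each trefoil group surjects onto $\ZZ/3\rtimes\ZZ/2$, taking the meridian to an involution. Hence $\pi_1(C\cup W_0)$ surjects onto $\Delta=(\ZZ/3)^n\rtimes\ZZ/2$, where $\ZZ/2$ acts by $-1$. The group $\Delta$ needs $n+1$ generators. Indeed, after Nielsen moves all but one of the generators lie in $(\ZZ/3)^n$, and these must span it. Let $\theta\colon\pi_1(\Sigma)\to\Delta$ be the induced surjection.

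Let $\Lambda$ be the kernel of the action of $\Mod(\Sigma)$ on the finite set of conjugacy classes of homomorphisms $\pi_1(\Sigma)\to\Delta$. Let $m$ be its index, so that $\Lambda$ contains all $m$-th powers. If $\varphi\in\Lambda$, then $\theta$ kills every curve of $\varphi(D(W_0))$, as well as every curve bounding a disk in $C$. So $\pi_1(C\cup\varphi W_0)$ surjects onto $\Delta$.

Let $\Lambda'$ consist of the elements of $\Lambda\cap\Mod(V)$ that act trivially on $H_1(\Sigma;\ZZ/m)$. It has finite index in $\Mod(V)$, so it has finitely many orbits on the nonseparating curves of $D(V)$. By Theorem~\ref{Thm:MMS}, there are a curve $c$ and elements $h_i\in\Lambda'$ with $d(h_ic,D(W_0))\to\infty$. Since $d(h_ic,h_iq_0)=d(c,q_0)$, we have $d(h_iq_0,D(W_0))\geq4$ for some $i$.

Put $W=h_i^{-1}W_0$. It is complementary and satisfies (1). It satisfies (3) because $\varphi h_i^{-1}\in\Lambda$. Finally, $H_1(C\cup W;\ZZ/m)$ and $H_1(C\cup W_0;\ZZ/m)$ are the same quotient of $H_1(C;\ZZ/m)$. In this quotient $\beta=0$ and $\alpha$ has order $m$, which gives (2).
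\end{proof}

We also need hyperbolic structures on the pieces to be glued to $C$.

\begin{lemma}\label{Lem:Pieces}
Each of the following has a complete finite volume hyperbolic metric whose boundary consists of totally geodesic 3-punctured spheres.
\begin{enumerate}
\item $W\setminus Q$, where $W$ is a handlebody bounded by $\Sigma$ and $Q$ is a pants decomposition with $d(Q,D(W))\geq3$.
\item $(\operatorname{int}S\times[0,1])\setminus(Q_0\times\{0\}\cup Q_1\times\{1\})$, where $S$ is a compact connected orientable surface with $\chi(S)\leq-2$, and $Q_0,Q_1$ are pants decompositions of $S$ with no interior curve in common.
\end{enumerate}
\end{lemma}

\begin{proof}
By Thurston's hyperbolization theorem for pared manifolds~\cite{Morgan}, it suffices to rule out essential disks and annuli whose boundaries miss the removed curves. Every essential curve missing a pants decomposition is parallel to one of its curves.

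In (1), such a disk would give $d(Q,D(W))=0$. An essential annulus in $W$ boundary compresses to an essential disk that can be made disjoint from it, which would give $d(Q,D(W))\leq1$. In (2) there are no such disks. An essential annulus would be vertical, and would give a curve common to $Q_0$ and $Q_1$.
\end{proof}

\section{Cusp shapes of tunnel number $n$ knots}\label{Sec:Knots}

Fix a maximally pinched structure on $C$ as in Proposition~\ref{Prop:Pinched}, with pinched curves $P$ and cusp parameter $\tau'$. The curve $s\in P$ lies in $D(V)$ and has $\ell_s\neq0$, so it is nonseparating. Let $S$ be the complement of an open annulus around $s$. It has genus $n$ and two boundary components. The curves $P'=P\setminus s$ form a pants decomposition of $S$. Put $T=\prod_{p\in P'}T_p$.

Call a curve in $S$ a \emph{band curve} if it cobounds a pair of pants with the two components of $\bdy S$. A band curve is separating in $\Sigma$. It is a band sum of two parallel copies of $s$, so it lies in $D(V)$. Homeomorphisms of $S$ take band curves to band curves, whether or not they extend over $V$. This is the reason that one pinched curve in $D(V)$ is enough.

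Choose a band curve $\delta$ that meets every curve of $P'$ essentially. For example, apply a high power of a pseudo-Anosov map of $S$ to any band curve. For $p\in P'$ we have $i(T_\delta p,p)=i(\delta,p)^2>0$. So $P'$ and $T_\delta P'$ have no curve in common.

By Theorem~\ref{Thm:MMS}, $D(V)$ is unbounded. Choose a nonseparating $q_0\in D(V)$ with $d(q_0,s)\geq3$, and extend it to a pants decomposition $Q\subset D(V)$. Since $s\in T_\delta P$, the decompositions $Q$ and $T_\delta P$ have no curve in common.

For a vector of integers $\mathbf k=(k_0,k_s,(k_q)_{q\in Q})$, define
\begin{equation}\label{Eqn:Phi}
\varphi_{\mathbf k}=\bigl(T_s^{k_s}T^{k_0}\bigr)\bigl(T_\delta T^{-k_0}T_\delta^{-1}\bigr)\prod_{q\in Q}T_q^{k_q}.
\end{equation}
The middle factor is a multitwist along $T_\delta P'$. Write $\mathbf k\to\infty$ if every entry tends to infinity in absolute value.

\begin{proposition}\label{Prop:Glue}
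Let $W$ be any handlebody bounded by $\Sigma$ with $d(q_0,D(W))\geq4$, and let $M_{\mathbf k}=C\cup\varphi_{\mathbf k}W$.
\begin{enumerate}
\item For every $\mathbf k$, Dehn filling $M_{\mathbf k}$ along $\alpha$ gives $V\cup W$.
\item As $\mathbf k\to\infty$, the manifolds $M_{\mathbf k}$ are eventually hyperbolic, and their cusp parameters with respect to $\alpha,\beta$ converge to $\tau'$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta'=T^{k_0}\delta$, which is again a band curve. Regrouping~\eqref{Eqn:Phi} gives
\begin{equation}\label{Eqn:Regroup}
\varphi_{\mathbf k}=T_s^{k_s}\,T_{\delta'}\,T_\delta^{-1}\prod_{q\in Q}T_q^{k_q}.
\end{equation}
Every curve here lies in $D(V)$. So $\varphi_{\mathbf k}$ extends over $V$, which proves (1).

For (2), write $C\cup W=C\cup(\Sigma\times[0,2])\cup W$. Let $\widehat M$ be obtained from this manifold by removing $\bdy_-C$ and
\[
s\times[0,1],\qquad P'\times\{0\},\qquad T_\delta P'\times\{1\},\qquad Q\times\{2\}.
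\]
Removing the annulus $s\times[0,1]$ is equivalent to removing the single curve $s\times\{0\}$. So $\widehat M$ is the complement of a link in the interior of $C\cup W$.

The three levels $0,1,2$ meet $\widehat M$ in 3-punctured spheres, which cut it into four pieces:
\begin{itemize}
\item $C$, pinched along $P$;
\item $S\times[0,1]$, pinched along $P'$ below and $T_\delta P'$ above;
\item $\Sigma\times[1,2]$, pinched along $T_\delta P$ below and $Q$ above;
\item $W$, pinched along $Q$.
\end{itemize}
The first piece has our fixed hyperbolic structure. The other three have structures with geodesic boundary by Lemma~\ref{Lem:Pieces}; note that $d(Q,D(W))\geq3$. The 3-punctured sphere has a unique complete hyperbolic structure, so the pieces glue by isometries. Thus $\widehat M$ is a complete finite volume hyperbolic manifold, and its cusp at $\bdy_-C$ has parameter $\tau'$.

Surgery on a curve $c$ in a level surface, with coefficient $\pm1/k$ relative to the surface framing, amounts to cutting along that level and regluing by $T_c^k$. Fill the link components so as to reglue levels $0$, $1$ and $2$ by the first, second and third factors of~\eqref{Eqn:Phi}. Seen from $C$, the disk set of $W$ becomes $\varphi_{\mathbf k}(D(W))$. So the filled manifold is the interior of $M_{\mathbf k}$. All the filling slopes go to infinity as $\mathbf k\to\infty$, and (2) follows from Thurston's Dehn filling theorem.
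\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:TunnelN} and~\ref{Thm:Tunnel1}]
It suffices to treat $\tau\in\calR_n$, with $n\geq1$. Use Proposition~\ref{Prop:Pinched} to choose the structure on $C$ with $|\tau'-\tau|<\epsilon/2$. Choose $\delta$, $q_0$ and $Q$ as above, and take $m$ and $W$ from Lemma~\ref{Lem:Handlebody}. By Proposition~\ref{Prop:Glue}(1), each $M_{\mathbf k}$ is the exterior of a knot $K_{\mathbf k}\subset S^3$ with meridian $\alpha$. We use only vectors $\mathbf k$ whose entries are multiples of $m$.

We first find the tunnel number. The exterior $M_{\mathbf k}$ has a Heegaard splitting of genus $n+1$. By~\eqref{Eqn:Phi} and Lemma~\ref{Lem:Handlebody}(3), its fundamental group needs $n+1$ generators, so it has no splitting of smaller genus. Hence $K_{\mathbf k}$ has tunnel number $n$.

Next we arrange that the longitude is $\beta$. The curves $\delta$ and $\delta'$ are separating, so~\eqref{Eqn:Regroup} and Lemma~\ref{Lem:Framing} give
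\[
\nu(\varphi_{\mathbf k}W)=\nu(W)\pm\Bigl(k_s\ell_s^2+\sum_{q\in Q}k_q\ell_q^2\Bigr).
\]
The curves of $Q$ span the kernel of $H_1(\Sigma)\to H_1(V)$, and this kernel maps onto $\ZZ\alpha\subset H_1(C)$. So the integers $\ell_q$, $q\in Q$, have greatest common divisor $1$. Since $m$ divides $\nu(W)$, the equation $\nu(\varphi_{\mathbf k}W)=0$ has a solution $\mathbf k_1$ with entries in $m\ZZ$.

The coefficient $\ell_s^2$ is nonzero, and so is some $\ell_q^2$. So the corresponding homogeneous equation has a solution $\mathbf k_2$ with entries in $m\ZZ$, none of them zero.

Put $\mathbf k=\mathbf k_1+t\,\mathbf k_2$ for $t\in\ZZ$. Then $K_{\mathbf k}$ has longitude $\beta$, and $\mathbf k\to\infty$ as $t\to\infty$. By Proposition~\ref{Prop:Glue}(2), for large $t$ the knot $K_{\mathbf k}$ is hyperbolic and $|\tau(K_{\mathbf k})-\tau'|<\epsilon/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:AnyY}]
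Let $n=\max\{2,g\}$. Stabilize a minimal genus Heegaard splitting of $Y$ at least once, to genus $n+1$. Campisi and Rathbun~\cite{CampisiRathbun} proved that one handlebody of a stabilized splitting has cores whose exteriors inherit splittings of arbitrarily large distance. So we can write $Y=V'\cup W'$, where some nonseparating $c\in D(V')$ has $d(c,D(W'))\geq4$.

Given a point of moduli space, represent it by $\tau\in\calR_n$. Choose the structure on $C$, and then $\delta$, $q_0$ and $Q$, as above. Identify $V$ with $V'$ by an orientation preserving homeomorphism taking $q_0$ to $c$, and let $W$ be the handlebody corresponding to $W'$. By Proposition~\ref{Prop:Glue}, the manifolds $M_{\mathbf k}$ are exteriors of knots in $Y$ of tunnel number at most $n$. They are eventually hyperbolic, with cusp parameters converging to $\tau'$, and $\tau'$ may be taken arbitrarily close to $\tau$.
\end{proof}

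\section{Short meridians}\label{Sec:Short}

We do not claim that the constant $4/5$ in Theorem~\ref{Thm:TunnelN} is optimal. However, known results show that it cannot be replaced by $0$. So the passage to moduli space in Corollary~\ref{Cor:Dense} is unavoidable.

\begin{proposition}\label{Prop:Lower}
Every hyperbolic knot $K\subset S^3$ has $\Im\tau(K)\geq\sqrt3/18$.
\end{proposition}

\begin{proof}
Let $L$ be the length of the meridian on the boundary of the maximal horoball neighborhood of the cusp. This torus has area $L^2\Im\tau(K)$, and its area is at least $2\sqrt3$ by~\cite{GHMTY}. Filling along the meridian gives $S^3$, so $L\leq6$ by the 6-Theorem~\cite{Agol,LackenbyWord}.
\end{proof}

\end{document}
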